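\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\textbf{Sharp large time behaviour of bistable fronts on nonnegatively curved manifolds and in convex domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the bistable equation $\partial_tu=\Delta u+f(u)$ on a complete manifold with nonnegative Ricci curvature, or in an unbounded convex domain, with a compactly supported datum that spreads. Let $U$ be the one-dimensional wave, $c$ its speed, and $G$ the Green function of $-\Delta+c^2/4$. We prove that the transition from $1$ to $0$ takes place where $-\frac2c\ln G(x,o)=ct+O(1)$. If the sectional curvature is nonnegative, and in every smooth convex domain, $u(t,x)$ is uniformly asymptotic to $U\big(-\frac2c\ln G(x,o)-ct+s^\infty(x)\big)$, where $s^\infty$ is continuous on the Martin compactification. Under the Ricci bound alone, we give a necessary and sufficient condition for this convergence. Earlier results of this precision relied on symmetries of the space or of its ends. Here no symmetry, bounded geometry or model at infinity is assumed.
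\end{abstract}

\section{Introduction}

\subsection{The question}

Throughout the paper, $N\ge2$ and $M$ is one of the following:
\begin{itemize}
\item[(A)] a complete, connected, noncompact $N$-dimensional Riemannian manifold without boundary, with $\mathrm{Ric}\ge0$;
\item[(B)] the closure of a smooth unbounded convex domain of $\R^N$. All equations then carry the Neumann condition on $\partial M$.
\end{itemize}
We are interested in the behaviour, as $t\to+\infty$, of the solution of
\begin{equation}\label{eq}
\partial_tu=\Delta u+f(u),\quad t>0,\ x\in M,\qquad u(0,\cdot)=u_0.
\end{equation}
The function $f\in C^\infty([0,1])$ vanishes at $0$ and $1$ and is bistable: for some $\theta\in(0,1)$,
$$
f<0\text{ on }(0,\theta),\quad f>0\text{ on }(\theta,1),\quad f'(0)<0,\quad f'(1)<0,\quad\int_0^1f>0.
$$
There is then a unique pair $(c,U)$, with $0<U<1$, such that
$$
U''+cU'+f(U)=0,\qquad U(-\infty)=1,\quad U(0)=1/2,\quad U(+\infty)=0.
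$$
Moreover $c>0$, $U'<0$, $U'$ decays exponentially and $U''/U'$ is bounded, see \cite{FM}. We assume that $0\le u_0\le1$, that $u_0$ has compact support, and that
\begin{equation}\label{spread}
u(t,\cdot)\to1\ \text{ locally uniformly as }t\to+\infty.
\end{equation}
This holds as soon as $u_0=1$ on a ball of radius $R(N,f)$. Indeed, by the Laplacian comparison theorem, the radially decreasing Euclidean solutions of \cite{AW} provide sub-solutions on $M$.

In $\R^N$, the front lags behind the sphere of radius $ct$ by $\frac{N-1}c\ln t$, and the solution converges to a shifted wave. What replaces this delay on a general $M$, and does the convergence survive? The answer is given by a linear equation. Fix an interior point $o\in M$, let $p_t$ be the heat kernel, and set
$$
\kappa=\frac c2,\qquad G(x,y)=\int_0^\infty e^{-\kappa^2t}p_t(x,y)\,dt,\qquad\psi(x)=-\frac1\kappa\ln G(x,o).
$$
We modify $\psi$ in a small ball around $o$ to make it smooth. Let $\widehat M$ be the Martin compactification of $M$ for $-\Delta+\kappa^2$. It is a compact metrisable space, and the points of $\widehat M\setminus M$ are the locally uniform limits of $G(x_n,\cdot)/G(x_n,o)$ as $x_n\to\infty$.

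\begin{theorem}\label{t1}
Assume that $M$ has nonnegative sectional curvature, or is of type (B). There is a continuous function $s^\infty$ on $\widehat M$ such that
\begin{equation}\label{conv}
\lim_{t\to+\infty}\ \sup_{x\in M}\big|u(t,x)-U\big(\psi(x)-ct+s^\infty(x)\big)\big|=0.
\end{equation}
\end{theorem}

To state what happens under the Ricci bound alone, we define
$$
\omega(x)=2-\Big(\max_{B(x,1)}\psi-\min_{B(x,1)}\psi\Big),
$$
all balls being closed. We call a sequence $(x_n)$ \emph{flat} if $x_n\to\infty$ and $\omega(x_n)\to0$. Such sequences abound: along every ray $\gamma$ issued from $o$ we have $\int_0^R|\omega(\gamma(s))|\,ds=O(\ln R)$, see Section \ref{ssflat}.

\begin{theorem}\label{t2}
Let $M$ be of type (A) or (B).
\begin{itemize}
\item[(i)] For every $\e>0$ there is $B>0$ such that
\begin{align*}
u(t,x)&\le\e&&\text{if } t\ge1\text{ and }\psi(x)\ge ct+B,\\
u(t,x)&\ge1-\e&&\text{if } t\ge B\text{ and }\psi(x)\le ct-B.
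\end{align*}
\item[(ii)] There is $s^\infty\in C(\widehat M)$ such that, along every flat sequence,
$$
\lim_{n\to\infty}\ \sup_{t\ge1}\big|u(t,x_n)-U\big(\psi(x_n)-ct+s^\infty(x_n)\big)\big|=0.
$$
\item[(iii)] If $\omega\to0$ at infinity, then \eqref{conv} holds. Conversely, if \eqref{conv} holds with some bounded function in place of $s^\infty$, then $\omega\to0$ at infinity.
\end{itemize}
\end{theorem}

For a metric $dr^2+J(r)^2d\Theta^2$ with $J$ concave, integration of the radial equation gives
$$
\psi=r+\frac{N-1}c\ln J(r)+\mathrm{const}+o(1).
$$
The delay on a paraboloid is thus half the Euclidean one, and it is bounded on a capped cylinder.

\subsection{Relation to earlier works}

On the line, convergence to shifted waves is the theorem of Fife and McLeod \cite{FM}. In $\R^N$, the spreading speed was found by Aronson and Weinberger \cite{AW}, and the logarithmic delay by Uchiyama \cite{Uc}. Yagisita \cite{Ya} and Roussier \cite{Ro} treated nearly radial data, and showed that the shift may depend on the direction. The closest result to ours is that of Roquejoffre and Roussier-Michon \cite{RR2}, who proved convergence in $\R^N$ for general compactly supported data, with a Lipschitz shift on the unit sphere. This sphere is the Martin boundary of $\R^N$, so Theorem \ref{t1} contains their convergence statement, though not the Lipschitz bound. Their proof uses radial barriers and derivatives along rotations, neither of which is available on a general $M$.

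In domains, sharp results have been obtained when the geometry at infinity is explicit. We mention \cite{BHM} for exterior domains and \cite{GHS} for domains with cylindrical branches. In funnels ending with a circular cone, Hamel and Zhang \cite{HZ} locate the front up to $O(1)$ and prove that it becomes locally planar. These domains are not convex, and they are not covered here.

On manifolds, the reference work is that of Matano, Punzo and Tesei \cite{MPT} on the hyperbolic space. It deals with propagation, extinction, spreading speeds and asymptotic symmetry. For the Fisher-KPP equation on the same space, Gonz\'alez, Gonz\'alvez and Quir\'os \cite{GGQ} recently obtained convergence to a wave for data whose symmetries reduce the problem to one variable. To our knowledge, even the position of the front up to $O(1)$ was open on a general manifold of nonnegative curvature, and in a general convex domain.

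Several of our tools come from earlier works. The transformation $e^{-c\psi/2}$ is the Hopf--Cole transformation that governs almost planar Euclidean fronts in \cite{RR1}. The corrections of the wave by small functions of time are those of \cite{FM}. Barriers built on distance functions go back to Evans, Soner and Souganidis \cite{ESS}, and we use a two-point maximum principle in the manner of Andrews and Clutterbuck \cite{AC}. Giving different speeds to the two points, in order to bring in the dimension, is the idea behind the space-time Wasserstein estimates of Kuwada \cite{Ku}. Lemma \ref{liou} adapts the sliding argument of Berestycki and Hamel \cite{BH}. Finally, as in \cite{FM,RR2}, convergence is obtained by restarting a stability estimate at a large time.

\subsection{Strategy of the proof, plan of the paper}

Inserting $U(\Psi(x)-ct)$ in \eqref{eq} leaves the error $U'\Delta\Psi+U''(|\nabla\Psi|^2-1)$. It is orthogonal to the adjoint translation mode $e^{cz}U'(z)$ exactly when
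\begin{equation}\label{phase}
\Delta\Psi=\kappa(|\nabla\Psi|^2-1),\quad\text{that is,}\quad\Delta e^{-\kappa\Psi}=\kappa^2e^{-\kappa\Psi}.
\end{equation}
A smooth solution of \eqref{phase} will be called a \emph{phase}. The usual next step would be to add correctors, but this calls for pointwise bounds on higher derivatives, which the Ricci bound does not give. Instead, we compare $u$ at a point $x$ with $\Psi$ at a distant point $y$. At a contact point the gradient of $U^{-1}(u)$ essentially has norm one, so the term in $U''$ disappears. The distance between the two points is made to grow and then to shrink, at a cost that is integrable in time. This gives a stability estimate for all times.

Section 2 collects what we need about phases and flat sequences. The stability estimate is proved in Section 3, together with Theorem \ref{t2} (i). The proofs are completed in Section 4, and Section 5 lists some questions.

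\section{Bounds on the phases and preparation of the geometry}

We write $r=d(o,\cdot)$. Differential inequalities for locally Lipschitz functions are meant weakly. In case (B), test functions need not vanish on $\partial M$.

\subsection{Known facts}

The space $M$ is an RCD$(0,N)$ space. Such spaces, among which we count the point, are proper and geodesic, and $P_t$ denotes their heat semigroup. We use the following results.
\begin{itemize}
\item[(F1)] On $M$ we have $\Delta d(y,\cdot)\le(N-1)/d(y,\cdot)$. If $w>0$ solves the heat equation in $(0,\infty)\times B(x,R)$ and $1<\alpha\le2$, then, at $(t,x)$,
$$
|\nabla\ln w|^2-\alpha\,\partial_t\ln w\le C_N\Big(\frac1t+\frac1{(\alpha-1)R^2}\Big),
$$
see \cite{LY} and \cite[Theorem 1.4]{ZZ}.
\item[(F2)] On an RCD$(0,N)$ space, the heat kernel is continuous, positive, of unit mass, and $p_t(x,y)\le C_N|B(y,\sqrt t)|^{-1}e^{-d(x,y)^2/5t}$ \cite{JLZ}. We have $\mathrm{Lip}(P_tg)\le t^{-1/2}\|g\|_\infty$ \cite{AGS}. The heat flow contracts the $\infty$-Wasserstein distance \cite{Sa}. Hence, for continuous $g$ of at most exponential growth,
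\begin{equation}\label{winf}
\max_{B(x,R)}P_tg\le P_t\Big(\max_{B(\cdot,R)}g\Big)(x).
\end{equation}
\item[(F3)] A sequence of pointed RCD$(0,N)$ spaces $(X_n,x_n)$, normalised by $|B(x_n,1)|=1$, subconverges in the measured Gromov--Hausdorff sense to a space $(X,x_\infty)$ of the same kind \cite{GMS}, and the heat kernels converge \cite{AHT}. Thus, if continuous functions $g_n$ converge locally uniformly to $g$ and $|g_n|\le Ce^{Cd(x_n,\cdot)}$, then $P_tg_n\to P_tg$.
\item[(F4)] If an RCD$(0,N)$ space $X$ contains a line, then $X=\R\times Y$ as a metric measure space, where $Y$ is RCD$(0,N)$ and the line is of the form $\R\times\{y\}$ \cite{CC,Gi}. The heat kernel is then a product \cite{AGS}. The same splitting holds if $X$ carries a function $\phi$ with $\Delta\phi=0$ and $|\nabla\phi|=1$ a.e., and $\phi$ is then the first coordinate \cite{ABS}.
\end{itemize}
By a \emph{limit along} $(x_n)$ we mean a subsequential limit $(X,x_\infty)$ of $(M,x_n)$.

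\subsection{Phases}

\begin{lemma}\label{grad}
If $\Psi$ is a phase in $B(x,R)$ and $R\ge1$, then $|\nabla\Psi(x)|\le1+C/R$. Moreover,
\begin{equation}\label{back}
\min_{d(x,y)=R}\psi(y)\le\psi(x)-R+C\ln(1+R)\quad\text{for }1\le R\le r(x)-1,
\end{equation}
and
\begin{equation}\label{log}
|\psi-r|\le C\ln(2+r).
\end{equation}
\end{lemma}
\pf For the gradient bound, apply (F1) to $e^{\kappa^2t-\kappa\Psi}$ with $\alpha=1+1/R$, and let $t\to\infty$. This also gives the upper bound on $\psi$ in \eqref{log}.

Let $I$ be the increasing solution of $I''+\frac{N-1}sI'=\kappa^2I$ with $I(0)=1$. It satisfies $I(R)\ge C^{-1}R^{-(N-1)/2}e^{\kappa R}$ for $R\ge1$. By (F1), $I(d(x,\cdot))$ is a super-solution of $\Delta h=\kappa^2h$. Comparing it with $e^{-\kappa\psi}$ in $B(x,R)$ gives \eqref{back}. Since $\psi$ is bounded from below by (F2), the choice $R=r(x)-1$ completes the proof of \eqref{log}. \qed

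An \emph{exterior phase} is a function $\Psi$ such that, outside a compact set, $\Psi$ is a phase and $\Psi-\psi$ is bounded.

\begin{lemma}\label{ext}
Let $\Psi$ be an exterior phase.
\begin{itemize}
\item[(a)] The function $\Psi-\psi$ has a limit at every point of $\widehat M\setminus M$.
\item[(b)] In a limit $X$ along $x_n\to\infty$, the functions $\Psi-\Psi(x_n)$ subconverge to a $1$-Lipschitz function $\Psi_\infty$ such that $P_te^{-\kappa\Psi_\infty}=e^{\kappa^2t}e^{-\kappa\Psi_\infty}$. This function is concave along every line of $X$.
\end{itemize}
\end{lemma}
\pf Multiply $e^{-\kappa\Psi}$ by a cut-off function of $\psi$, equal to $1$ near infinity. We obtain a smooth bounded function $h$ for which $j=\kappa^2h-\Delta h$ has compact support. Duhamel's formula reads
\begin{equation}\label{duh}
h-e^{-\kappa^2t}P_th=\int_0^te^{-\kappa^2s}P_sj\,ds.
\end{equation}
Letting $t\to\infty$ gives $h(x)=\int G(x,y)j(y)\,dy$, and (a) follows on dividing by $G(x,o)$.

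For fixed $t$, the right side of \eqref{duh} is $O(e^{-r^2/6t})$ at infinity, which is negligible with respect to $h$. So Lemma \ref{grad} and (F3) give the first part of (b). Given a line, write $X=\R\times Y$. For every $t>0$, the function $z\mapsto e^{-\kappa\Psi_\infty(z,y)}$ is the convolution of $e^{-z^2/4t}$ with a positive function. Its product with $e^{z^2/4t}$ is therefore a Laplace transform, hence log-convex. It remains to let $t\to\infty$. \qed

\subsection{Flat sequences}\label{ssflat}

Lemma \ref{grad} shows that $\omega$ is bounded and that $\omega\ge-C/r$. Along a ray $\gamma$ issued from $o$ we also have $\omega(\gamma(s))\le2-\psi(\gamma(s+1))+\psi(\gamma(s-1))$. Integrating and using \eqref{log} gives the bound $\int_0^R|\omega(\gamma(s))|\,ds=O(\ln R)$ announced above.

Set $L=\Delta-c\nabla\psi\cdot\nabla$. In $\{r>1\}$, the function $\psi-\frac1\kappa\ln k$ is a phase if and only if $Lk=0$, and
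\begin{equation}\label{lyap}
L\psi=-\kappa(1+|\nabla\psi|^2)\le-\kappa.
\end{equation}
With $h=e^{-\kappa\psi}$, define
$$
H=e^{\kappa}\min_{B(\cdot,1)}h-e^{-\kappa}\max_{B(\cdot,1)}h=e^{-\kappa}(e^{\kappa\omega}-1)\max_{B(\cdot,1)}h,\qquad W=\frac Hh.
$$
Thus $W$ is the product of $\omega$ by a function lying between two positive constants.

\begin{lemma}\label{flat}
We have $LW\le0$ in $\{r>3\}$. In every limit along a flat sequence, $X=\R\times Y$ and $\psi_\infty(z,y)=z$.
\end{lemma}
\pf By \eqref{duh}, $P_th=e^{\kappa^2t}h+o(t)$ as $t\to0$, uniformly in $\{r\ge2\}$. Applying \eqref{winf} to $h$ and $-h$, we get $P_tH\le e^{\kappa^2t}H+o(t)$ in $\{r>3\}$. Hence $\Delta H\le\kappa^2H$ there, which means $LW\le0$.

Along a flat sequence, $H/h(x_n)$ subconverges to a function $H_\infty\ge0$ that vanishes at $x_\infty$. By Lemma \ref{ext} and \eqref{winf}, $P_1H_\infty\le e^{\kappa^2}H_\infty$, so $H_\infty\equiv0$. The $1$-Lipschitz function $\psi_\infty$ thus takes both values $\psi_\infty(x)\pm1$ in each ball $B(x,1)$. Joining unit segments, we obtain a line $\gamma$ with $\psi_\infty(\gamma(s))=s$. Split $X$ along this line, and let $s\to+\infty$ in
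$$
s-d(x,\gamma(s))\le\psi_\infty(x)\le-s+d(x,\gamma(-s)).
$$
This gives $\psi_\infty=z$. \qed

\begin{proposition}\label{sec}
Under the assumptions of Theorem \ref{t1}, $\omega\to0$ at infinity.
\end{proposition}
\pf We use Toponogov's theorem. In particular, $d(y,\gamma(s))^2-s^2$ is concave along every minimising unit speed geodesic $\gamma$, for every point $y$.

Let $x_n\to\infty$ and $r_n=r(x_n)$. Along a subsequence, minimising geodesics $[o,x_n]$ converge to a ray $\bar\gamma$, and the hinge comparison gives $d(x_n,\bar\gamma(r_n))=o(r_n)$. A minimising geodesic $\gamma_n$ from $x_n$ to $\bar\gamma(3r_n)$ therefore has length $2r_n+o(r_n)$. The concavity property, with $y=o$, yields
\begin{equation}\label{out}
r(\gamma_n(s))\ge r_n+(1-\e_n)s,\qquad\e_n\to0.
\end{equation}
Consequently, the union of $[o,x_n]$ and $\gamma_n$ subconverges to a line $\gamma$ in a limit along $(x_n)$, with $\gamma(0)=x_\infty$.

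Let $2\le s\le\sqrt{r_n}/2$. By \eqref{back} there is $y$, at distance $s^2$ from $\gamma_n(s)$, such that $\psi(y)\le\psi(\gamma_n(s))-s^2+C\ln s$. The concavity property gives
$$
d(y,x_n)+d(y,\gamma_n(2s))\le2\sqrt{s^4+s^2}\le2s^2+1.
$$
The two corresponding geodesics lie in $\{r\ge r_n/2\}$, where $|\nabla\psi|\le1+C/r_n$. Hence
$$
\psi(x_n)+\psi(\gamma_n(2s))\le2\psi(\gamma_n(s))+C\ln s.
$$
The slopes $a_n(s)=(\psi(\gamma_n(s))-\psi(x_n))/s$ thus satisfy $a_n(2s)\le a_n(s)+C(\ln s)/s$. We iterate this up to a scale $s_n\in[\sqrt{r_n}/2,\sqrt{r_n}]$, where $a_n(s_n)\ge1-o(1)$ by \eqref{log} and \eqref{out}. In the limit,
$$
\psi_\infty(\gamma(s))\ge s-C\ln s\quad\text{for }s\ge2.
$$
But $\psi_\infty\circ\gamma$ is concave and $1$-Lipschitz by Lemma \ref{ext}, so its slope is identically $1$. Hence $\omega(x_n)\to0$ along the subsequence, which suffices. \qed

\section{Boundedness of the shift}

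The aim of this section is the following stability estimate. The sign $\sigma=1$ gives an upper bound for $u$, and $\sigma=-1$ a lower bound.

\begin{theorem}\label{stab}
There are $\ell_0$ and $C_0$, depending only on $N$ and $f$, with the following property. Let $\ell\ge\ell_0$, $t_0\ge1$ and $\sigma\in\{1,-1\}$. Let $\Psi\in C(M)$ tend to $+\infty$ at infinity, and be a phase with $|\nabla\Psi|\le1+\ell^{-4}$ in $\{\Psi>ct_0-5\ell\}$. Assume that
\begin{equation}\label{init}
\sigma\big(u(t_0,\cdot)-U(\Psi-ct_0)\big)\le\ell^{-2}\quad\text{on }M.
\end{equation}
Then, for all $t\ge t_0$, all $x\in M$ and all $y$ such that $\Psi(y)=ct+3\sigma\ell$,
\begin{equation}\label{est}
\sigma\Big(u(t,x)-U\big(\sigma(3\ell-\max\{d(x,y),\ell\})\big)\Big)\le C_0\ell^{-1/2}.
\end{equation}
Moreover, for $t\ge t_0$,
\begin{equation}\label{far}
\begin{array}{lll}
u\le C_0\ell^{-1/2}&\text{in }\{\Psi\ge ct+3\ell\}&\text{if }\sigma=1,\\
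u\ge1-C_0\ell^{-1/2}&\text{in }\{\Psi\le ct-3\ell\}&\text{if }\sigma=-1.
\end{array}
\end{equation}
\end{theorem}

\noindent{\bf Proof of Theorem \ref{t2} (i).} Fix $\ell\ge\ell_0$ with $C_0\ell^{-1/2}\le\e$, and take $\Psi=\psi-R+ct_0$. By Lemma \ref{grad}, the assumptions on $\Psi$ hold for large $R$. Since $u(1,\cdot)$ vanishes at infinity, \eqref{init} holds with $\sigma=1$ and $t_0=1$ if $R$ is large enough. For this $R$, \eqref{spread} shows that \eqref{init} holds with $\sigma=-1$ and $t_0$ large. We conclude by \eqref{far}. \qed

In the rest of the section, the constants $C$ depend only on $N$ and $f$, and $\ell_0$ is increased whenever needed.

\subsection{A two-point inequality}

\begin{lemma}\label{two}
Let $m>0$, and assume that $v(x)+w(y)-d(x,y)^2/(2m)$ has a local maximum at $(x,y)$. Here $v$ and $w$ are smooth near $x$ and $y$, and satisfy the Neumann condition in case (B). Then $|\nabla v(x)|=|\nabla w(y)|=d(x,y)/m$, and
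\begin{equation}\label{tp}
\alpha^2\Delta v(x)+\beta^2\Delta w(y)\le\frac{N(\alpha-\beta)^2}m\quad\text{for all }\alpha,\beta\ge0.
\end{equation}
\end{lemma}
\pf In case (A), let $\gamma:[0,1]\to M$ be a minimising geodesic from $x$ to $y$, let $(e_i)$ be a parallel orthonormal frame along it, and set $j(s)=(1-s)\alpha+s\beta$. The energy $E_i(\tau)=\int_0^1|\dot\gamma_\tau|^2$ of the curve $\gamma_\tau=\exp_\gamma(\tau je_i)$ is at least the squared distance between its ends, with equality at $\tau=0$. So
$$
v(\gamma_\tau(0))+w(\gamma_\tau(1))-\frac{E_i(\tau)}{2m}
$$
has a local maximum at $\tau=0$. The first variation gives the gradients. The second one gives \eqref{tp}, because
$$
\frac12\sum_iE_i''(0)=N(\alpha-\beta)^2-\int_0^1j^2\,\mathrm{Ric}(\dot\gamma,\dot\gamma)\le N(\alpha-\beta)^2.
$$

In case (B), suppose that $x\in\partial M$, with outer normal $\nu(x)$. The normal derivative of our function at $x$ is $-(x-y)\cdot\nu(x)/m$. It is nonpositive by convexity and nonnegative by maximality, so it vanishes. The same holds at $y$, and the full gradient is zero in all cases. If both points are on $\partial M$, the tangent hyperplane at $x$ contains $y$, so that $\nu(x)=\nu(y)$. The Hessian is therefore nonpositive on the vectors $(\alpha e,\beta e)$ for all $e$ in an open half-space, hence for all $e$. We sum over an orthonormal basis. \qed

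\subsection{The comparison function}

Fix $t_1\ge t_0$. For $t\in[t_0,t_1]$ set
$$
\lambda(t)=\big(\ell^{3/2}+\min\{t-t_0,t_1-t\}\big)^{2/3}.
$$
Time derivatives are taken from the left. We have $\lambda\ge\ell$ and
\begin{equation}\label{lam}
\lambda(t_0)=\lambda(t_1)=\ell,\qquad|\dot\lambda|\le\lambda^{-1/2},\qquad\int_{t_0}^{t_1}\lambda^{-2}\,dt\le6\ell^{-1/2}.
\end{equation}

Define $v(t,x)$ by
$$
u=U(-\sigma v)+\sigma\lambda^{-2}
$$
where $0<u-\sigma\lambda^{-2}<1$, and set $v=-\infty$ elsewhere. Then $v$ is continuous with values in $[-\infty,+\infty)$, and $v\le C\ln\lambda$. Where it is finite,
\begin{equation}\label{eqv}
\partial_tv=\Delta v+\sigma\frac{U''}{U'}(1-|\nabla v|^2)+\sigma c+F,\qquad
F=\frac{\sigma(f(u)-f(U))+2\dot\lambda\lambda^{-3}}{|U'|},
\end{equation}
with $U$ and its derivatives evaluated at $-\sigma v$. The numerator of $F$ is at most $C\lambda^{-2}$. Since $f'(0)$ and $f'(1)$ are negative, it is at most $-\lambda^{-2}/C$ when $|v|\ge C$. By the exponential decay of $U'$,
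\begin{equation}\label{F}
F\le\lambda^{-2}\big(C-C^{-1}e^{|v|/C}\big).
\end{equation}

Next, set
$$
\chi(\xi)=\begin{cases}\xi-3-\ln(\xi-2)\quad\text{for }\xi>2,&\text{if }\sigma=1,\\
-\ln\big(1-(\xi-3)^2\big)\quad\text{for }2<\xi<4,&\text{if }\sigma=-1,\end{cases}
$$
and $\chi=+\infty$ elsewhere. In both cases $\chi\ge0$, $\chi(3)=0$ and $0\le\chi''\le2(1+\chi'^2)$. With $A=N/\kappa$, define
$$
\xi(t,y)=\frac{\sigma(\Psi(y)-ct)}\lambda,\qquad w=\lambda\xi-A\chi(\xi),\qquad\mu=-\frac{A\chi'(\xi)}\lambda.
$$
Since $ct-4\lambda$ is increasing, $\Psi$ is a phase wherever $w$ is finite. Writing $p=|\nabla\Psi|$, we find there
\begin{equation}\label{eqw}
\begin{gathered}
\partial_tw=-\sigma c-\mu(\sigma c+\xi\dot\lambda),\qquad|\nabla w|=|1+\mu|\,p,\\
\Delta w=\sigma\kappa(1+\mu)(p^2-1)-\nu p^2,\qquad0\le\nu:=\frac{A\chi''}{\lambda^2}\le\frac{2A}{\lambda^2}+\frac{2\mu^2}A.
\end{gathered}
\end{equation}

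Finally, set
$$
g(t,d)=\min_{m\ge\lambda(t)}\frac{d^2+m^2}{2m},\qquad\Phi(t,x,y)=v(t,x)+w(t,y)-g(t,d(x,y)).
$$
The minimum is reached at $m=\max\{d,\lambda\}$, and $d\le g\le\max\{d,\lambda\}$.

\subsection{The estimate at a contact point}

\begin{lemma}\label{contact}
Let $t\in(t_0,t_1]$. If $\Phi(t,\cdot,\cdot)$ reaches its maximum at $(x,y)$, and this maximum is in $[0,1]$, then $\partial_t\Phi(t,x,y)\le C\lambda^{-2}$.
\end{lemma}
\pf We may assume $\partial_t\Phi\ge0$. Let $d=d(x,y)$. Lemma \ref{two} applies with $m=\max\{d,\lambda\}$. In particular,
$$
|\nabla v|=|\nabla w|=\frac dm\le1,\qquad\Delta v\le\frac Nm,\qquad\Delta w\le\frac Nm.
$$
Set $Q=1-d^2/m^2\in[0,1]$. Since $\partial_tg=\dot\lambda Q/2$, equations \eqref{eqv} and \eqref{eqw} give
\begin{equation}\label{main}
0\le\partial_t\Phi\le\Delta v-\mu(\sigma c+\xi\dot\lambda)+CQ+F.
\end{equation}

\noindent\emph{Step 1: $|\mu|\le C(Q+1/\lambda)$.} If $\sigma\mu\ge0$, then $\xi\le4$, so $\mu(\sigma c+\xi\dot\lambda)\ge\kappa|\mu|$, and the claim follows from \eqref{main} and \eqref{F}. If $\sigma=1$ and $\mu<0$, then $|\mu|\le A/\lambda$ because $\chi'\le1$. If $\sigma=-1$ and $\mu>0$, then $p\le1/(1+\mu)$, and
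$$
\frac N\lambda\ge\Delta w\ge\kappa\Big(1+\mu-\frac1{1+\mu}\Big)-\frac{2A}{\lambda^2}-\frac{2\mu^2}{A(1+\mu)^2}\ge\Big(\kappa-\frac1{2A}\Big)\mu-\frac{2A}{\lambda^2}.
$$
This gives $\mu\le C/\lambda$.

\smallskip
\noindent\emph{Step 2: the two points are far apart.} By Step 1, $|\mu|\le C$. So $|\chi'(\xi)|\le C\lambda$, which implies $\chi(\xi)\le\xi+C\ln\lambda$. Also, \eqref{main} gives $F\ge-C\xi$, so that $|v|\le C\ln(\lambda\xi)$ by \eqref{F}. As $\xi>2$, we obtain
$$
g=v+w-\Phi\ge\lambda\xi-A\xi-C\ln(\lambda\xi)\ge\tfrac34\lambda\xi>\lambda.
$$
Therefore $m=d\ge\frac34\lambda\xi$ and $Q=0$, and Step 1 improves to $|\mu|\le C/\lambda$.

\smallskip
\noindent\emph{Step 3: cancellation of the terms of order $1/\lambda$.} We now have $p=1/(1+\mu)$. Since $c=2\kappa$, \eqref{eqw} becomes
\begin{equation}\label{Dw}
\Delta w=-\sigma c\mu+O(\lambda^{-2}).
\end{equation}
Suppose that $\xi\ge4$. Then $\sigma=1$ and $\mu\le-A/(2\lambda)$, so $\Delta w\ge N/\lambda-C\lambda^{-2}$. This contradicts $\Delta w\le N/d\le N/(3\lambda)$. Hence $\xi<4$, and the number $\tau=\sigma\xi\dot\lambda/c$ satisfies $\tau^2\le C/\lambda$. Apply \eqref{tp} with $\alpha=1$ and $\beta=\sqrt{1+\tau}$. Together with \eqref{Dw}, it gives
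$$
\Delta v\le-(1+\tau)\Delta w+\frac{N\tau^2}\lambda\le\mu(\sigma c+\xi\dot\lambda)+C\lambda^{-2}.
$$
We insert this in \eqref{main} and use \eqref{F}. \qed

\subsection{Conclusion}

We first estimate $\Phi$ at time $t_0$. Set $\rho=\Psi-ct_0$. By \eqref{init} and the bound $v\le C\ln\ell$, we have $v(t_0,x)\le-\max\{\sigma\rho(x),-\ell\}$. For $y$ such that $w(t_0,y)$ is finite, put
$$
D=\sigma\rho(y)-\max\{\sigma\rho(x),-\ell\}\le\ell(\xi+1).
$$
The gradient bound on $\Psi$ is valid wherever $-\ell\le\sigma\rho\le\sigma\rho(y)$. Integrating it along a geodesic from $y$ to $x$ gives $D\le(1+\ell^{-4})d(x,y)$. Hence
$$
\Phi(t_0,x,y)\le D-d(x,y)-A\chi(\xi)\le\ell^{-3}(\xi+1)-A\chi(\xi)\le C\ell^{-3}.
$$

The set $\{\Phi\ge0\}$ is compact in $[t_0,t_1]\times M^2$. Indeed, if $\sigma=-1$, then $y$ stays in a compact set, while $v$ and $w$ are bounded from above. If $\sigma=1$, then $x$ stays in a compact set, because $u\le e^{Ct}P_tu_0$ vanishes at infinity. In that case we also have $w\le(1-\frac A{2\lambda})(\Psi-ct)+C$, and $\Psi\le r+o(r)$ by Lemma \ref{grad}. So $\Phi\to-\infty$ as $y\to\infty$.

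Let $C_1$ be larger than the constants in the initial estimate and in Lemma \ref{contact}. By \eqref{lam}, the function $C_1\ell^{-3}+C_1\int_{t_0}^t\lambda^{-2}$ is at most $1$ for large $\ell$. Lemma \ref{contact} then forbids a first contact between this function and $\Phi$. Thus $\Phi(t_1,\cdot,\cdot)\le C\ell^{-1/2}$. For $y$ such that $\xi(t_1,y)=3$, this reads
$$
v(t_1,x)\le\max\{d(x,y),\ell\}-3\ell+C\ell^{-1/2},
$$
which gives \eqref{est} at the arbitrary time $t_1$.

Taking $x=y$ in \eqref{est}, and increasing $C_0$, we obtain \eqref{far} on the lateral boundary $\{\Psi=ct+3\sigma\ell\}$. It holds at $t=t_0$ by \eqref{init}. The constant $C_0\ell^{-1/2}$ is a super-solution and $1-C_0\ell^{-1/2}$ is a sub-solution, so the maximum principle gives \eqref{far}. Theorem \ref{stab} is proved. \qed

\section{Convergence}

Define the arrival time and the shift by
$$
T(x)=\min\{t\ge1:\ u(t,x)\ge1/2\},\qquad S(x)=cT(x)-\psi(x).
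$$
By Theorem \ref{t2} (i), $S$ is bounded, and $u(T(x),x)=1/2$ outside a compact set. Two more results are needed. The first identifies the profile, and the second controls the shift.

\begin{proposition}\label{loc}
Let $(x_n)$ be flat and $R>0$. Then
$$
\sup_{t\ge1,\ x\in B(x_n,R)}\big|u(t,x)-U(\psi(x)+S(x_n)-ct)\big|\to0,\qquad\sup_{B(x_n,R)}|S-S(x_n)|\to0.
$$
\end{proposition}

\begin{theorem}\label{approx}
For every $\e\in(0,1)$ there is an exterior phase $\Psi$ such that $\limsup|cT(x_n)-\Psi(x_n)|\le5\e$ along every flat sequence.
\end{theorem}

Let us first explain how to pass to the limit in \eqref{eq}. Fix $\Lambda>\max|f'|$, so that $f_\Lambda(u)=f(u)+\Lambda u$ is strictly increasing. An \emph{entire solution} on an RCD$(0,N)$ space $X$ is a continuous function $u:\R\times X\to[0,1]$ such that
$$
u=\mathcal Kf_\Lambda(u),\qquad(\mathcal Kg)(t,\cdot)=\int_0^\infty e^{-\Lambda s}P_sg(t-s,\cdot)\,ds.
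$$
By (F2) and Duhamel's formula, entire solutions are Lipschitz in space and continuous in time, with moduli depending only on $N$ and $f$. The same is true of the solution of \eqref{eq} for $t\ge1$. So, by (F3), in every limit along $x_n\to\infty$, the functions $u(T(x_n)+\cdot,\cdot)$ subconverge to an entire solution $u_\infty$.

We now deduce the main theorems. The two statements above are proved afterwards.

\medskip
\noindent{\bf Proof of Theorem \ref{t2} (ii), (iii), and of Theorem \ref{t1}.} Let $\mathcal F\subset\widehat M\setminus M$ be the set of limits of flat sequences. By Theorem \ref{approx} and Lemma \ref{ext} (a), $S(x_n)$ converges whenever $(x_n)$ is flat and tends to some $\zeta\in\mathcal F$. Interlacing two sequences shows that the limit $s^\infty(\zeta)$ depends only on $\zeta$. By a diagonal argument, $\mathcal F$ is closed and $s^\infty$ is continuous on $\mathcal F$. Extend it continuously to $\widehat M$. As $\widehat M$ is compact, $S(x_n)-s^\infty(x_n)\to0$ along every flat sequence, and (ii) follows from Proposition \ref{loc}.

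If $\omega\to0$ at infinity, then (ii) and \eqref{spread} give \eqref{conv}. With Proposition \ref{sec}, this proves Theorem \ref{t1}.

Conversely, assume \eqref{conv} with a bounded shift, and take a limit along any $x_n\to\infty$. Then $u_\infty=U(\phi-ct)$, where $\phi$ is locally Lipschitz and $\phi-\psi_\infty$ is bounded. The equation and the chain rule give, in the weak sense,
$$
\Delta\phi=\frac{U''}{U'}(\phi-ct)\,(1-|\nabla\phi|^2)\quad\text{for every }t\in\R.
$$
Since $U''/U'$ is not constant, $|\nabla\phi|=1$ a.e. and $\Delta\phi=0$. By (F4), $x_\infty$ lies on a line along which $\phi$ has slope $1$. On this line $\psi_\infty-\phi$ is bounded and, by Lemma \ref{ext}, concave. It is thus constant, and $\omega(x_n)\to0$ along the subsequence. This proves (iii). \qed

\subsection{The limiting profile}

\begin{lemma}\label{liou}
Let $Y$ be an RCD$(0,N)$ space and $u(t,z,y)$ an entire solution on $\R\times Y$. Assume that $u\to1$ as $z-ct\to-\infty$ and $u\to0$ as $z-ct\to+\infty$, uniformly. Then $u=U(z-ct+s)$ for some $s\in\R$.
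\end{lemma}
\pf Fix $R>0$. For $a\ge0$, set
$$
u_a(t,z,y)=\max\{u(t+\tau,z+c\tau+a,y'):\ |\tau|\le R,\ d(y,y')\le R\}.
$$
The operator $\mathcal K$ commutes with the translations in $t$ and $z$. So \eqref{winf}, applied on $Y$, gives $u_a\le\mathcal Kf_\Lambda(u_a)$.

Choose $\delta\in(0,1/2)$ such that $f'\le-\delta$ on $[0,\delta]\cup[1-\delta,1]$. Choose $B$ such that $u\le\delta$ for $z-ct\ge B$ and $u\ge1-\delta$ for $z-ct\le-B$. We claim that, if $u_a\le u$ in the strip $\Sigma=\{|z-ct|\le B\}$, then $u_a\le u$ everywhere. Indeed, let $m=\sup(u_a-u)^+$. Where $u_a>u$, the two values lie both in $[0,\delta]$ or both in $[1-\delta,1]$. Hence $f_\Lambda(u_a)-f_\Lambda(u)\le(\Lambda-\delta)m$ everywhere. Applying $\mathcal K$ gives $m\le(1-\delta/\Lambda)m$, that is, $m=0$.

Since the heat kernel is a product, the identity $u=\mathcal Kf_\Lambda(u)$ gives $\inf_\Sigma u>0$. So $u_a\le u$ for large $a$. Let $a$ be the smallest nonnegative number with this property, and suppose $a>0$. By the claim and uniform continuity, $u-u_a$ tends to $0$ along a sequence $(t_n,z_n,y_n)$ of $\Sigma$. Translate $(t,z)$ by $(t_n,ct_n)$, take $y_n$ as base point of $Y$, and pass to the limit by (F3). We obtain a new pair $(Y,u)$, satisfying the same assumptions, for which $u_a\le u$ with equality at some point at time $0$. At this point,
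$$
0=u-u_a\ge\mathcal K\big(f_\Lambda(u)-f_\Lambda(u_a)\big),
$$
so $u\equiv u_a$ for $t\le0$. Start from a point where $t=-nR$ and $z-ct=-B$, and use this identity $n$ times. We reach a point where $z-ct=-B+na$ and $u\ge1-\delta$, which is impossible for large $n$.

Thus $a=0$ for every $R$. So $u$ depends only on $z-ct$, and we conclude by the uniqueness of the wave. \qed

\noindent{\bf Proof of Proposition \ref{loc}.} In every limit along $(x_n)$ we have $X=\R\times Y$ and $\psi_\infty=z$, by Lemma \ref{flat}. Theorem \ref{t2} (i) allows us to apply Lemma \ref{liou} to $u_\infty$. Since $u_\infty(0,x_\infty)=1/2$, we get $u_\infty=U(z-ct)$. This proves the first statement for bounded $t-T(x_n)$, and the other times are covered by Theorem \ref{t2} (i). The second statement follows by taking $t=T(x)$. \qed

\subsection{Proof of Theorem \ref{approx}}

We trap $u$ between two phases at a large time, and show that they nearly coincide along flat sequences. The parameters are chosen in the order $\ell$, $B$, $R$, $\delta$, $a$.

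\medskip
\noindent\emph{Step 1: slowly varying bounds for the shift.} Fix $\ell\ge\ell_0$ such that
\begin{equation}\label{ell}
C_0\ell^{-1/2}<\min\big\{\tfrac12-U(\e),\ U(-\e)-\tfrac12\big\}.
\end{equation}
By Theorem \ref{t2} (i), there is $B\ge1+\|S\|_\infty$ such that, for $t\ge B$, we have $u\le\ell^{-2}$ in $\{\psi\ge ct+B\}$ and
$$
U(\psi+B-ct)-\ell^{-2}\le u\le U(\psi-B-ct)+\ell^{-2}\quad\text{on }M.
$$
Call a point $x$ good if $|u(t,x)-U(\psi(x)+S(x)-ct)|\le\ell^{-2}$ for all $t\ge1$. Set $\tilde S^\pm=S$ at good points and $\tilde S^\pm=\mp B$ elsewhere. For $\delta>0$, define
$$
S^+(x)=\inf_y\big(\tilde S^+(y)+\delta d(x,y)\big),\qquad S^-(x)=\sup_y\big(\tilde S^-(y)-\delta d(x,y)\big).
$$
These functions are $\delta$-Lipschitz, take their values in $[-B,B]$, and satisfy
\begin{equation}\label{trap}
U(\psi+S^--ct)-\ell^{-2}\le u\le U(\psi+S^+-ct)+\ell^{-2}\quad\text{for }t\ge B.
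\end{equation}
Proposition \ref{loc}, applied on balls of radius $2B/\delta$, shows that
\begin{equation}\label{gap}
S^-(x_n)-S^+(x_n)\to0\quad\text{along every flat sequence.}
\end{equation}

\noindent\emph{Step 2: the two phases.} Let $a$ be a large regular value of $\psi$ and $\Omega=\{\psi>a\}$, so that $r>3$ and $|\nabla\psi|\le2$ in $\Omega$. Let $k^\pm$ be continuous, equal to $e^{-\kappa S^\pm}$ outside $\Omega$, and such that
$$
Lk^\pm=0\ \text{ in }\Omega,\qquad e^{-\kappa B}\le k^\pm\le e^{\kappa B}.
$$
They are obtained by solving the Dirichlet problem with data $e^{-\kappa S^\pm}$ in $\{a<\psi<b\}$, and letting $b\to\infty$ along regular values. Then
$$
\Psi^\pm=\psi-\frac1\kappa\ln k^\pm\mp\e
$$
are phases in $\Omega$, and $|\Psi^\pm-\psi|\le B+1$.

Set $ct_0=a+R$, with $R\ge B+5\ell+3$ and $a$ so large that $t_0\ge B$. The sets $\{\Psi^\pm>ct_0-5\ell\}$ are at distance at least $(R-5\ell-B-1)/2$ from $M\setminus\Omega$. By Lemma \ref{grad}, we may fix $R$, independently of $\delta$ and $a$, so that $|\nabla\Psi^\pm|\le1+\ell^{-4}$ on these sets.

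For $x_0\in\Omega$, let $Z=\sqrt{1+d(x_0,\cdot)^2}+C(\psi-a)$. By (F1) and \eqref{lyap}, we have $LZ\le0$ in $\Omega$ if $C=C(N,c)$ is large. The inequality
$$
|k^\pm-e^{-\kappa S^\pm(x_0)}|\le\kappa e^{\kappa B}\delta Z
$$
holds on $\{\psi=a\}$ and near infinity, hence in $\Omega$. We evaluate it at $x_0$. It shows that $\delta$ can be fixed, independently of $a$, so that
$$
\Psi^+\le\psi+S^+\quad\text{and}\quad\Psi^-\ge\psi+S^-\quad\text{in }\{\psi\le a+2R\}.
$$
In $\{\psi>a+2R\}$, both $u(t_0,\cdot)$ and $U(\Psi^--ct_0)$ are at most $\ell^{-2}$. In view of \eqref{trap}, Theorem \ref{stab} applies to $\Psi^+$ with $\sigma=1$, and to $\Psi^-$ with $\sigma=-1$.

\medskip
\noindent\emph{Step 3: the phases bound the arrival time.} Let $(x_n)$ be flat, and write $\Psi$ for the phase associated with $\sigma$. The numbers
$$
d_n=3\ell+\sigma\big(cT(x_n)-\Psi(x_n)\big)
$$
are bounded. They are positive for large $n$, by \eqref{far}, \eqref{ell} and $u(T(x_n),x_n)=1/2$.

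In a limit along $(x_n)$ we have $X=\R\times Y$ and $\psi_\infty=z$. The function $\Psi_\infty-z$ is bounded, and concave in $z$ by Lemma \ref{ext}. So $\Psi_\infty$ has slope $1$ along the line through $x_\infty$. By the intermediate value theorem, there are thus points $y_n$ such that
$$
\Psi(y_n)=\Psi(x_n)+\sigma d_n=cT(x_n)+3\sigma\ell,\qquad d(x_n,y_n)\le d_n+o(1).
$$
Now \eqref{est} at $(T(x_n),x_n,y_n)$, together with \eqref{ell}, forces $d(x_n,y_n)>3\ell-\e$. Using both signs, we obtain
\begin{equation}\label{sand}
\Psi^+(x_n)-\e-o(1)\le cT(x_n)\le\Psi^-(x_n)+\e+o(1).
\end{equation}

\noindent\emph{Step 4: the two phases are close.} Set $\e'=\kappa e^{-\kappa B}\e$. Recall that $W$ is comparable to $\omega$, and that $W\ge-C/r$. By \eqref{gap}, there is $\eta>0$, independent of $a$, such that
$$
e^{-\kappa S^+}-e^{-\kappa S^-}\le\e'\quad\text{wherever }r\ge1/\eta\text{ and }W\le\eta.
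$$
Let $K=e^{\kappa B}/\eta$. We fix $a$ so large that $r\ge1/\eta$ and $KW\ge-\e'$ in $\overline\Omega$. Distinguishing between $W\le\eta$ and $W>\eta$, we see that the bounded function
$$
V=k^+-k^--2\e'-KW
$$
is nonpositive on $\{\psi=a\}$. By Lemma \ref{flat}, $LV\ge0$ in $\Omega$. By \eqref{lyap} and the maximum principle, $V\le\tau(\psi-a)$ in $\Omega$ for every $\tau>0$, so $V\le0$. Along a flat sequence $W(x_n)\to0$, whence
$$
\Psi^-(x_n)-\Psi^+(x_n)=2\e+\frac1\kappa\ln\frac{k^+(x_n)}{k^-(x_n)}\le4\e+o(1).
$$
With \eqref{sand}, this proves the theorem for $\Psi=\Psi^+$. \qed

\section{Further questions and remarks}

Theorem \ref{t2} (iii) reduces uniform convergence to a property of the Green function. We do not expect this property to hold on every manifold with $\mathrm{Ric}\ge0$. On manifolds of infinite topological type, such as those of \cite{SY}, the distance function has critical points arbitrarily far away, and the front should keep colliding with itself. Theorem \ref{t2} (i) still locates it, but we do not describe its profile along sequences that are not flat.

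A second question is when $s^\infty$ really depends on the direction. It may do so in $\R^N$, by \cite{Ro,Ya}. On the other hand, if $M$ is as in Theorem \ref{t1} and its Martin boundary is a single point, the theorem shows that any two spreading solutions are asymptotically time translates of each other. It would be interesting to know which continuous functions on the Martin boundary arise as shifts.

Lastly, the stability of $0$ enters in particular through \eqref{F} and Lemma \ref{liou}. For ignition and pushed monostable nonlinearities, we expect the same statements to hold, with exponential weights ahead of the front. We have not carried this out.

\end{document}
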